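\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}{Question}[section]
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{definition-no}{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\MS}{\operatorname{SS}}
\newcommand{\ms}{\operatorname{ss}}
\newcommand{\bx}{\operatorname{Box}}

\begin{document}

\title[Symplectic structures on $\R^{2n}$ are Borel complete]{Symplectic structures on $\R^{2n}$ are Borel complete for every $n\geq 2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

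\begin{abstract}
The symplectic forms on $\R^{2n}$ make up a Polish space, on which symplectomorphism is an analytic equivalence relation. We determine its complexity: for every $n\geq 2$, it is Borel bireducible with isomorphism of countable graphs. Thus the isomorphism problem for any class of countable structures reduces to the classification of symplectic structures on $\R^4$. The lower bound is attained by open subsets of the standard $\R^{2n}$ which are diffeomorphic to $\R^{2n}$ and contain a symplectic copy of it, so that no capacity tells them apart. These domains are camel spaces with infinitely many walls. We use microlocal sheaf theory to show that the tree formed by their chambers is a symplectic invariant.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A \emph{symplectic structure} on $\R^{2n}$ is a closed nondegenerate $2$-form. Two such forms are \emph{symplectomorphic} if one is the pullback of the other under a diffeomorphism. By Darboux's theorem, all of them are locally isomorphic to
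\[
\omega_0=dx_1\wedge d\xi_1+\cdots+dx_n\wedge d\xi_n,
\]
and for $n=1$ the total area is a complete invariant \cite{GrS}. Gromov discovered in \cite{Gr} that, for $n\geq2$, there are structures which do not even embed into the standard one. Many further examples have been found since then; see \cite{BP,Ca} for explicit constructions, and \cite{SS,Mc,AS} for Stein structures in higher dimensions. The examples closest to ours are the \emph{camel spaces} of Eliashberg--Gromov \cite{EG} and McDuff--Traynor \cite{MT}, obtained by deleting from $(\R^{2n},\omega_0)$ a hyperplane with a hole in it. These works produce infinite, and even uncountable, families of distinct structures. They leave open how difficult it is to classify all of them.

Descriptive set theory gives this problem a precise meaning.

\begin{definition-no}
Let $E$ and $F$ be equivalence relations on Polish spaces $X$ and $Y$. We say that $E$ is \emph{Borel reducible} to $F$ if some Borel map $X\to Y$ induces an injection $X/E\to Y/F$. If each relation is Borel reducible to the other, they are \emph{Borel bireducible}.
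\end{definition-no}

Informally, such a map converts any system of complete invariants for $F$ into one for $E$. The benchmark relevant to us is isomorphism of graphs with vertex set $\N$. Isomorphism of countable structures in any countable language is Borel reducible to it \cite[Chapter 13]{Gao}.

\begin{definition-no}
An equivalence relation is \emph{classifiable by countable structures} if it is Borel reducible to isomorphism of countable graphs. It is \emph{Borel complete} if isomorphism of countable graphs is Borel reducible to it.
\end{definition-no}

For \emph{smooth} structures on $\R^4$, the question of finding the position of the classification problem in this hierarchy is recorded in \cite{Fo} and \cite[Question 6]{BS}. We solve the corresponding problem for symplectic structures, in all dimensions. Our main result, Corollary \ref{cor:main}, states that \emph{for every $n\geq2$, symplectomorphism of symplectic structures on $\R^{2n}$ is Borel bireducible with isomorphism of countable graphs}. The smooth structure is the standard one throughout, and we make no claim about the question for exotic smoothings.

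The substance of the result is Borel completeness. This is a stronger property than being non-Borel: isomorphism of countable abelian $p$-groups, for instance, is neither Borel nor Borel complete \cite{FS}. Since the underlying manifold is fixed and contractible, a graph has to be encoded by purely symplectic means. Moreover, each of our examples embeds into $(\R^{2n},\omega_0)$ and contains a copy of it. Consequently, all generalized capacities in the sense of \cite{CHLS} are constant on a family whose classification is as hard as possible.

The proof goes as follows. From $\R^{2n}$ we delete infinitely many parallel walls, each with a square window of side $2\cdot10^j$ for some $j$. The walls whose windows have side at most $2\cdot 10^j$ divide the space into chambers, and as $j$ varies the chambers form a tree. It is elementary that the domain depends only on this tree and the left-to-right order of its levels. The work lies in recovering the tree from the domain. The camel theorem provides many non-isotopic large balls, but this is not enough: one has to match the chambers of two symplectomorphic domains \emph{bijectively}, without knowing all the large balls up to isotopy. We therefore replace balls by sheaves. A sheaf with only scalar endomorphisms must choose a side of every wall with a small window, and every sufficiently large sheaf receives a long-lived morphism from a standard one. The existence of such a morphism in one direction or the other is a symmetric relation, and this symmetry produces the bijection.

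Several ingredients come from earlier work. Obtaining the camel theorem from symplectic reduction along the wall is an idea of Viterbo \cite{Vi}; see also \cite{Bu}. The sheaf-theoretic framework is due to Tamarkin \cite{Ta}, and we use it in the form developed in \cite{GKS,GS,AI}. Torsion estimates for sheaves were applied to non-squeezing in \cite{Ta,Gu}. The passage from graphs to trees is a variant of the tree of tuples of Friedman and Stanley \cite{FS}.

Section \ref{sec:param} sets up the space of symplectic structures and proves the upper bound. Section \ref{sec:camel} introduces the domains and constructs symplectomorphisms between them. Section \ref{sec:tree} shows that the tree of chambers is a symplectic invariant. The reduction is assembled in Section \ref{sec:main}, and Section \ref{sec:final} lists some questions.

Throughout, $n\geq2$ is fixed and $\N$ contains $0$. We identify $\R^{2n}$ with $T^*\R^n$, with coordinates $(x,\xi)$, and abbreviate
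\[
q=x_1,\qquad p=\xi_1,\qquad z=(y,\eta)=(x_2,\xi_2).
\]
Open subsets of $\R^{2n}$ carry the form $\omega_0$ unless another one is specified.

\section{Parametrizing symplectic structures}\label{sec:param}

\subsection{Background on symplectic embeddings and notation}

We denote by $\mathcal S_n$ the set of symplectic forms on $\R^{2n}$. It is a $G_\delta$ subset of the Fr\'echet space of smooth $2$-forms, and hence a Polish space. Let $B$ be the closed unit ball of $\R^{2n}$. All symplectic embeddings in this paper are between manifolds of dimension $2n$, and all isotopies are through symplectic embeddings. We will use two standard facts, for which we refer to \cite[Chapters 3 and 10]{MS}. Let $M$ be a symplectic manifold without boundary.

\begin{enumerate}
\item[(S1)] Let $(e_s)_{s\in[0,1]}$ be an isotopy of embeddings of a simply connected symplectic manifold $O$ into $M$, and let $C\subset O$ be compact. Then there is a compactly supported Hamiltonian diffeomorphism $\alpha$ of $M$ with $\alpha\circ e_0=e_1$ on $C$. Its support can be taken inside any given neighborhood of $\bigcup_se_s(C)$.
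\item[(S2)] For every symplectic form $\kappa$ on $B$, the isotopy classes of symplectic embeddings $(B,\kappa)\to M$ are open in the $C^\infty$ topology. In particular, there are only countably many of them.
\end{enumerate}

\subsection{Classification by countable structures}

\begin{proposition}\label{prop:upper}
Symplectomorphism on $\mathcal S_n$ is classifiable by countable structures.
\end{proposition}

\begin{proof}
Enumerate the $1$-forms $\lambda$ on $\R^{2n}$ whose coefficients are rational polynomials, and let $\mathcal K$ be the set of those forms $d\lambda$ which are nondegenerate on $B$. For $\kappa,\kappa'\in\mathcal K$, let $[\kappa,\kappa']$ be the countable set of isotopy classes of symplectic embeddings $(B,\kappa)\to(\operatorname{int}B,\kappa')$. Given $\omega\in\mathcal S_n$, define a countable structure $M_\omega$ as follows. It has one sort $M_\omega(\kappa)$ for every $\kappa\in\mathcal K$, consisting of the isotopy classes of symplectic embeddings $(B,\kappa)\to(\R^{2n},\omega)$. Each element of $[\kappa,\kappa']$ names the function $M_\omega(\kappa')\to M_\omega(\kappa)$ given by precomposition. We add an infinite sort with no structure, so that $M_\omega$ is infinite. Symplectomorphic forms clearly give isomorphic structures.

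We first show that $M_\omega$ can be computed in a Borel way. Let $\lambda_\omega$ be the radial primitive of $\omega$, and put $m_k(u)=ku$ for $k\geq1$ and $u\in\R^{2n}$. Take the first $\lambda$ in our enumeration such that, for all $s\in[0,1]$, the form $\omega_s=(1-s)d\lambda+s\,m_k^*\omega$ is nondegenerate on $2B$, and the vector field $X_s$ defined by
\[
\iota_{X_s}\omega_s=\lambda-m_k^*\lambda_\omega
\]
has norm less than $1/(4k)$ on $2B$. Any $\lambda$ that is $C^1$-close enough to $m_k^*\lambda_\omega$ on $2B$ qualifies. Put $\kappa_k=d\lambda$. By Moser's argument, the time-one flow of $X_s$ followed by $m_k$ is a symplectic embedding
\[
e_k\colon(B,\kappa_k)\to(\R^{2n},\omega)
\]
at distance less than $1/4$ from $m_k$. Hence $e_k(B)\subset e_{k+1}(\operatorname{int}B)$, and these sets exhaust $\R^{2n}$. The choice of $\lambda$ is Borel in $\omega$, and for fixed $\lambda$ the map $e_k$ depends continuously on $\omega$. By (S2), the class of $e_{k+1}^{-1}\circ e_k$ in $[\kappa_k,\kappa_{k+1}]$ is a Borel function of $\omega$. Since $M_\omega(\kappa)=\varinjlim_k[\kappa,\kappa_k]$, we obtain a Borel choice of a copy of $M_\omega$ with universe $\N$.

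Now let $f\colon M_\omega\to M_{\omega'}$ be an isomorphism. Consider the partial maps $e'\circ e^{-1}$, where $e$ and $e'$ are embeddings with $f[e]=[e']$. Given such a map, for all large $k$ we can write $e=e_k\circ g$ with $g(B)\subset\operatorname{int}B$. If $e''$ represents $f[e_k]$, then $e''\circ g$ is isotopic to $e'$. By (S1) we may choose $e''$ so that $e''\circ g=e'$. Then $e''\circ e_k^{-1}$ extends $e'\circ e^{-1}$. The range can be enlarged in the same way. Alternating these two steps, we get an increasing sequence of partial maps whose union is a symplectomorphism from $\omega$ to $\omega'$.
\end{proof}

\subsection{From domains to forms}

Call an open set $U\subset\R^{2n}$ \emph{star-shaped in $z$} if it contains $\{z=0\}$ and is invariant under multiplication of the coordinate $z$ by any number in $[0,1]$. Call a family $(U_G)$ of open sets, indexed by a Polish space, \emph{Borel} if $\{G\colon C\subset U_G\}$ is Borel for every compact set $C$.

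\begin{lemma}\label{lem:forms}
Let $(U_G)$ be a Borel family of open sets that are star-shaped in $z$. Then there is a Borel map $G\mapsto\omega_G\in\mathcal S_n$ such that $(\R^{2n},\omega_G)$ is symplectomorphic to $U_G$.
\end{lemma}

\begin{proof}
Enumerate the rational open balls as $B_1,B_2,\ldots$. Choose smooth functions $\chi_i\geq0$ with $\{\chi_i>0\}=B_i$, all of whose derivatives of order at most $i$ are bounded by $2^{-i}$. Let $\chi_G$ be the sum of those $\chi_i$ with $\overline{B_i}\subset U_G$. This function is smooth, bounded and Lipschitz, and it is positive exactly on $U_G$. Writing $v$ for the coordinates other than $z$, define
\[
\Theta_G\colon U_G\to\R^{2n},\qquad
\Theta_G(v,z)=\Bigl(v,\ z\int_0^1\frac{ds}{\chi_G(v,sz)}\Bigr).
\]
For fixed $v$, this map preserves each ray in the $z$-plane and has derivative $1/\chi_G$ along it. The integral of $1/\chi_G$ over the part of the ray lying in $U_G$ diverges. This follows from boundedness of $\chi_G$ if that part is infinite, and from the Lipschitz property if it is finite. Thus $\Theta_G$ is a smooth bijection with nonvanishing Jacobian. Put $\omega_G=(\Theta_G^{-1})^*\omega_0$. The map $G\mapsto\chi_G$ is Borel, and so the value of $\omega_G$ at each point is a Borel function of $G$. Countably many such evaluations generate the Borel structure of $\mathcal S_n$.
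\end{proof}

\section{Camel spaces with infinitely many walls}\label{sec:camel}

\subsection{Wall systems}

For $j\geq1$, set
\[
r_j=10^j,\qquad D_j=(-r_j,r_j)^2,\qquad b_j=4r_j^2,\qquad h_j=4b_j.
\]
The square $D_j$ is the $j$-th window, and $b_j$ is its area.

\begin{definition}
A \emph{wall system} is an increasing sequence $W=(W_j)_{j\geq1}$ of closed nowhere dense subsets of $\R$. Its \emph{camel space} is
\[
U_W=\{(x,\xi)\in\R^{2n}\colon\text{for every }j\geq 1,\text{ if }q\in W_j\text{ then }z\in D_j\}.
\]
\end{definition}

Since the windows exhaust the plane, only finitely many of these conditions matter on a bounded set. Hence $U_W$ is open, and it is clearly star-shaped in $z$. Note that membership in $U_W$ depends only on $q$ and $z$.

Put $W_0=\varnothing$. A \emph{gap of level $j$} is a component of $\R\setminus W_j$, and $P_j(W)$ denotes the set of these gaps, ordered from left to right. A gap is always considered together with its level. Every gap of level $j+1$ lies in a unique gap of level $j$, so the sets $P_j(W)$ are the levels of a rooted tree $P(W)$. An \emph{isomorphism} $P(W)\to P(W')$ is a sequence of bijections $f_j\colon P_j(W)\to P_j(W')$ such that $J\subset I$ implies $f_{j+1}(J)\subset f_j(I)$, for $I\in P_j(W)$ and $J\in P_{j+1}(W)$. It is an \emph{order isomorphism} if every $f_j$ is increasing.

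\subsection{Extending symplectic embeddings}

Camel spaces need not be star-shaped, but the extension after restriction principle of Ekeland and Hofer \cite{EH} still holds for them.

\begin{lemma}\label{lem:extend}
Let $\varphi\colon U_W\to\R^{2n}$ be a symplectic embedding and let $C\subset U_W$ be compact. Then some compactly supported Hamiltonian diffeomorphism of $\R^{2n}$ agrees with $\varphi$ on $C$.
\end{lemma}

\begin{proof}
Let $O$ be the intersection of $U_W$ with an open ball centered at the origin and containing $C$. Contracting the coordinate $z$ shows that $O$ is contractible. By (S1), it suffices to show that $\varphi|_O$ is isotopic to the inclusion. After a translation we may assume that $\varphi(0)=0$.

For $\lambda,\mu>0$, let $A_{\lambda,\mu}$ be the linear map which multiplies $q$ by $\mu$, multiplies $p$ by $\lambda^2/\mu$, and multiplies all other coordinates by $\lambda$. It multiplies $\omega_0$ by $\lambda^2$. Choose $\varepsilon\in(0,1)$ such that $\varepsilon z\in D_1$ on $O$. Then $A_{\lambda,\mu}(O)\subset U_W$ when $\lambda\leq1$ and $\mu=1$, and also when $\lambda\leq\varepsilon$. Let $(\lambda,\mu)$ run along the polygonal path with vertices $(1,1)$, $(\varepsilon,1)$, $(\varepsilon,\varepsilon)$, $(0,0)$. The maps
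\[
A_{\lambda,\mu}^{-1}\circ\varphi\circ A_{\lambda,\mu}\colon O\to\R^{2n}
\]
are symplectic embeddings. On the last segment they equal $u\mapsto\lambda^{-1}\varphi(\lambda u)$, which extends smoothly to $\lambda=0$ with value $d\varphi(0)$. The linear symplectic group is connected, so the proof is complete.
\end{proof}

\subsection{Constructing symplectomorphisms}

\begin{proposition}\label{prop:flexible}
If $P(W)$ and $P(W')$ are order isomorphic, then $U_W$ and $U_{W'}$ are symplectomorphic.
\end{proposition}

\begin{proof}
Let $(f_j)$ be an order isomorphism, and write $U=U_W$ and $U'=U_{W'}$. For an increasing diffeomorphism $\theta$ of $\R$, let $\theta_*$ be the symplectomorphism of $\R^{2n}$ which sends $(q,p)$ to $(\theta(q),p/\theta'(q))$ and fixes the other coordinates. Say that $\theta$ is \emph{good} at a point $u\in U$, with coordinates $q$ and $z$, if the following holds for every $j$ with $z\notin D_j$:
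\[
\theta(q)\in f_j(I),\quad\text{where $I$ is the gap of level $j$ containing $q$.}
\]
In that case $\theta_*(u)\in U'$, and $\theta^{-1}$ is good at $\theta_*(u)$ with respect to $(f_j^{-1})$. We make two observations about a compact set $C\subset U$.

(a) \emph{Some $\theta$ is good on $C$.} Choose $k$ such that $z\in D_k$ on $C$, and choose an increasing homeomorphism $I\to f_k(I)$ for each $I\in P_k(W)$. Their union is an increasing bijection between dense subsets of $\R$, so it extends to a homeomorphism $\theta_0$ of $\R$. A gap $I$ of level $j\leq k$ is the convex hull of the gaps of level $k$ inside it, and therefore $\theta_0(I)=f_j(I)$. For each $j<k$, the $q$-coordinates of the points of $C$ with $z\notin D_j$ form a compact subset of $\R\setminus W_j$. Hence any increasing diffeomorphism close enough to $\theta_0$ on a large interval is good on $C$.

(b) \emph{If $\theta_1$ and $\theta_2$ are good on $C$, then $\alpha''\circ\theta_{2*}=\theta_{1*}$ on $C$ for some symplectomorphism $\alpha''$ of $U'$.} Indeed, gaps are convex, so every convex combination of $\theta_1$ and $\theta_2$ is good on $C$. The resulting isotopy of $\R^{2n}$ keeps $C$ inside $U'$, and (S1) applies.

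Consider now the maps $\alpha'\circ\theta_*\circ\alpha|_C$, where $C\subset U$ is compact, $\alpha$ and $\alpha'$ are symplectomorphisms of $U$ and $U'$, and $\theta$ is good on $\alpha(C)$. Such a map extends to one of the same form on any compact set $C_2\supset C$. To see this, use (a) to choose $\theta_2$ good on $\alpha(C_2)$, and use (b) to correct $\theta_{2*}$ so that it agrees with $\theta_*$ on $\alpha(C)$. The inverse of such a map has the same form with $U$ and $U'$ exchanged, so the range can be enlarged as well. A back-and-forth construction along compact exhaustions of $U$ and $U'$ gives the desired symplectomorphism.
\end{proof}

\section{Computing the tree of a camel space}\label{sec:tree}

The aim of this section is to prove that $P(W)$ is determined by the symplectic manifold $U_W$. We start with the tools.

\subsection{Background on microlocal sheaf theory}

We use the notation of \cite{KS}, with coefficients in the field $\kk$ with two elements. The microsupport of $F$ is denoted by $\MS(F)$. For a manifold $M$, let $(t,\tau)$ be the coordinates on the second factor of $T^*M\times T^*\R$. Let $\D(M)$ be the full subcategory of the bounded derived category of sheaves on $M\times\R$ consisting of those $F$ for which $\MS(F)\subset\{\tau\geq0\}$ and $t$ is bounded on the support of $F$. Write $T_c$ for the direct image under $t\mapsto t+c$.

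The following facts can be found in \cite{GS} and \cite[Sections 3 and 4]{AI}. When $t$ is bounded on the support, the condition on $\MS(F)$ is equivalent to the natural map $\kk_{[0,\infty)}\star F\to F$ being an isomorphism, where $\star$ is convolution in $t$. The restriction maps $\kk_{[0,\infty)}\to\kk_{[c,\infty)}$ therefore induce morphisms
\[
\tau_c=\tau_c(F)\colon F\to T_cF\qquad(c\geq0).
\]
They are natural in $F$ and satisfy $\tau_c\circ\tau_d=\tau_{c+d}$; here and below we omit translation functors applied to morphisms. They commute with inverse images under maps $M'\to M$, with extension by zero, and with the functor $F\mapsto F_A=F\otimes\kk_{A\times\R}$ for locally closed $A\subset M$. For $G\in\D(\mathrm{pt})$, the stalk $G_t$ is $R\Gamma((-\infty,t];G)$, and $\tau_c$ acts on it by restriction to $(-\infty,t-c]$.

An object $F$ is \emph{$c$-torsion} if $\tau_c(F)=0$. This property passes to every $F_A$. Given a distinguished triangle $F'\to F\to F''\to F'[1]$ with $F''$ being $c$-torsion, naturality shows that $\tau_c(F)$ factors through $T_cF'\to T_cF$. If in addition $F'$ is $d$-torsion, then $F$ is $(c+d)$-torsion.

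\begin{definition}
An object $F\in\D(\R^n)$ is \emph{tame} if it has compact support and $\tau>0$ at every nonzero covector in $\MS(F)$. In this case
\[
\ms(F)=\{(x,\xi/\tau)\colon(x,t;\xi,\tau)\in\MS(F),\ \tau>0\}
\]
is a compact subset of $\R^{2n}$.
\end{definition}

If $F$ is tame and $g\colon M\to\R^n$ is smooth, then $g\times\mathrm{id}_\R$ is non-characteristic for $F$. Hence the microsupport of the inverse image is contained in the pullback of $\MS(F)$ \cite[Proposition 5.4.13]{KS}. Also, an object of $\D(M)$ vanishes over any open subset of $M$ above which its microsupport contains no nonzero covector. Indeed, its cohomology sheaves are locally constant there, and they vanish for large $t$.

We need two deeper results. The first is due to Guillermou, Kashiwara and Schapira \cite{GKS}; for this form of it, see \cite{GS} and \cite[Section 3.2]{AI}.

\begin{theorem}\label{thm:GKS}
Let $\Psi$ be a compactly supported Hamiltonian diffeomorphism of $\R^{2n}$. There is an autoequivalence $\widehat\Psi$ of the category of tame objects which commutes with shifts, with the functors $T_c$ and with the morphisms $\tau_c$, and satisfies $\ms(\widehat\Psi F)=\Psi(\ms(F))$.
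\end{theorem}

The second is the homotopy estimate of Asano and Ike \cite[Section 4]{AI}, which builds on \cite{GS}.

\begin{proposition}\label{prop:AI}
Let $H\in\D(M\times\R)$, let $s$ be the coordinate on the last factor of $M\times\R$, and let $\zeta$ be its dual coordinate. Write $H_s\in\D(M)$ for the restrictions of $H$. Suppose that $|\zeta|\leq L\tau$ on $\MS(H)$, and let $a>L$. Then there are morphisms $u\colon H_0\to T_aH_1$ and $v\colon H_1\to T_aH_0$ with $v\circ u=\tau_{2a}(H_0)$.
\end{proposition}

Finally, we record a case of the ghost lemma; compare \cite{Ch}.

\begin{lemma}\label{lem:ghost}
Let $F\in\D(\R^n)$. If $\tau_h(F)$ induces zero on all cohomology sheaves, then $F$ is $(n+3)h$-torsion.
\end{lemma}

\begin{proof}
Every sheaf on $\R^{n+1}$ has a flabby resolution of length at most $n+2$ \cite[Proposition 3.2.2]{KS}. Over a field, flabby sheaves are injective by Baer's criterion, since every subsheaf of $\kk_O$, with $O$ open, has the form $\kk_{O'}$ with $O'$ open. Call a morphism a \emph{ghost} if it is zero on cohomology sheaves. It suffices to show that a composite of $d+1$ ghosts ending in $G$ is zero, provided that every $H^i(G)$ has injective dimension at most $d$.

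Embed each $H^i(G)$ into its injective hull $I^i$. We have $\Hom(X,I^i[-i])=\Hom(H^i(X),I^i)$ for every $X$. So the embeddings give a morphism $G\to I=\bigoplus_iI^i[-i]$, and every ghost with target $I$ is zero. If $d=0$, then $G\cong I$ and we are done. Otherwise, complete this morphism to a distinguished triangle $G'\to G\to I\to G'[1]$. The cohomology sheaves of $G'$ have injective dimension at most $d-1$. The last ghost lifts to $G'$, and the composite of this lift with the preceding $d$ ghosts vanishes by induction.
\end{proof}

\subsection{Atoms and lenses}

\begin{definition}
Let $h,\ell>0$.
\begin{enumerate}
\item An \emph{$h$-atom} is a tame object $F$ such that, for $0\leq c<h$, the morphism $\tau_c(F)$ is the unique nonzero element of $\Hom(F,T_cF)$.
\item Objects $F,G\in\D(\R^n)$ are \emph{$\ell$-linked} if, possibly after exchanging them, there are $c\in\R$, $i\in\mathbb Z$ and $u\colon F\to T_cG[i]$ with $\tau_\ell\circ u\neq0$.
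\end{enumerate}
\end{definition}

An $h$-atom is an $h'$-atom for every $h'\leq h$. Both notions are preserved by the functors $\widehat\Psi$ of Theorem \ref{thm:GKS} and by their inverses.

Fix a smooth radial function $\beta\colon\R^n\to[0,1]$ with $\beta(0)=1$ and $|d\beta|\leq2$, which is strictly decreasing in $|x|$ on $[0,1]$ and vanishes for $|x|\geq1$. Given a center $c\in\R^n$, radii $\rho_1,\ldots,\rho_n>0$ and a \emph{height} $h>0$, put
\[
g(x)=h\,\beta\Bigl(\frac{x_1-c_1}{\rho_1},\ldots,\frac{x_n-c_n}{\rho_n}\Bigr),
\qquad E_g=\kk_{\{0\leq t<g(x)\}}.
\]
We call $E_g$ a \emph{lens}. It is the kernel of the surjection $\kk_{\{t\geq0\}}\to\kk_{\{t\geq g(x)\}}$. Hence it is tame, and $\ms(E_g)$ is contained in
\[
\bx(E_g)=\{(x,\xi)\colon|x_i-c_i|\leq\rho_i\text{ and }|\xi_i|\leq2h/\rho_i\text{ for all }i\}.
\]
A lens of height $h$ is an $h$-atom. Indeed, for $0\leq a<h$, a morphism $E_g\to T_aE_g$ is determined by a locally constant function on the nonempty connected set $\{a\leq t<g(x)\}$, and $\tau_a$ is nonzero at every point of this set.

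Let $W$ be a wall system. A \emph{lens in $U_W$} is a lens $E$ with $\bx(E)\subset U_W$. The projection of $\bx(E)$ to the $z$-plane is a rectangle of area $8h$. If $h\geq h_j$, this rectangle does not fit into $D_j$. The interval $[c_1-\rho_1,c_1+\rho_1]$ is then contained in a gap $I$ of level $j$, and we say that $E$ \emph{lies over} $I$.

There are lenses in $U_W$ of any prescribed height with $g$ supported in any prescribed nonempty open subset of $\R^n$. To find one, take an open cube in that subset and first choose $c_i$ and $\rho_i$ for $i\geq2$. The rectangle in the $z$-plane now lies in some $D_k$. Since $W_k$ is nowhere dense, we can choose $[c_1-\rho_1,c_1+\rho_1]$ disjoint from $W_k$.

\begin{lemma}\label{lem:chain}
Let $j\geq1$, and let $E$ and $E'$ be lenses in $U_W$ of height at least $h_j$ which lie over the same gap $I$ of level $j$. Then $E$ and $E'$ are the ends of a finite sequence of lenses in $U_W$, all of height at least $h_j$, in which consecutive terms are $2b_j$-linked.
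\end{lemma}

\begin{proof}
Write $h=h_j$, so that $2b_j=h/2$. Lowering the height of a lens to $h$ shrinks its box. The lowered lens is a subsheaf of the original one, and the inclusion followed by $\tau_{h/2}$ is nonzero at the point $(c,3h/4)$. We may thus assume that $E$ and $E'$ have height $h$.

Suppose that $E_g$ and $E_{g'}$ have height $h$ and $|g-g'|\leq h/4$. Since $g\leq g'+h/4$, restriction defines a morphism $E_g\to T_{h/4}E_{g'}$. Its composite with $\tau_{h/2}$ is nonzero at $(c,7h/8)$, where $c$ is the center of $g$. So these lenses are $h/2$-linked, and it suffices to join $E$ to $E'$ by a continuous path of lenses of height $h$ in $U_W$.

We first deform $E$ until $(c_2,\rho_2)=(0,5r_j)$. Choose $k$ such that $D_k$ contains all the rectangles arising along the straight path from the initial value of $(c_2,\rho_2)$ to this one. Shrink $[c_1-\rho_1,c_1+\rho_1]$ inside itself until it misses $W_k$, and then follow that path. The box stays in $U_W$ throughout. At the end, its rectangle is given by $|y|\leq5r_j$ and $|\eta|\leq32r_j/5$, so it lies in $D_{j+1}$. Do the same for $E'$, and then interpolate the remaining parameters linearly. During this last step $q\in I$ and $z\in D_{j+1}$ on the box, which therefore stays in $U_W$.
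\end{proof}

\subsection{Atoms choose a chamber}

Fix a wall system $W$. We write $F_{<w}$ for $F_{\{q<w\}}$, and similarly for the other order relations.

\begin{lemma}\label{lem:wall}
Let $F$ be tame with $\ms(F)\subset U_W$, and let $w\in W_j$. Then $F_{\{q=w\}}$ is $b_j$-torsion. If $F$ is moreover an $h_j$-atom, then $F_{\leq w}$ or $F_{\geq w}$ is $b_j$-torsion.
\end{lemma}

\begin{proof}
Write $r=r_j$ and $b=b_j$. Let $G\in\D(\R^{n-1})$ be the restriction of $F$ to $\{q=w\}$. By compactness, there is $r'<r$ such that $|y|\leq r'$ and $|\eta|\leq r'$ on $\ms(F)\cap\{q=w\}$. Hence every nonzero covector in $\MS(G)$ satisfies $|y|\leq r'$ and $|\eta|\leq r'\tau$. In particular, $G$ is supported in $\{|y|\leq r'\}$.

Let $H$ be the inverse image of $G$ under the map which replaces $y$ by $y+2rs$, where $s\in\R$ is a new variable. Then $|\zeta|\leq2rr'\tau$ on $\MS(H)$. Proposition \ref{prop:AI}, with $a=2r^2$, shows that $\tau_b(G)$ factors through $T_aH_1$. The supports of $G$ and $T_aH_1$ are disjoint, so $\tau_b(G)=0$. This proves the first assertion.

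For the second, consider the distinguished triangle
\[
F_{<w}\oplus F_{>w}\to F\to F_{\{q=w\}}\xrightarrow{+1}.
\]
It shows that $\tau_b(F)=e_-+e_+$, where $e_-\colon F\to T_bF$ factors through $T_bF_{<w}$ and $e_+$ factors through $T_bF_{>w}$. Since $\tau_b(F)$ is the unique nonzero element of $\Hom(F,T_bF)$, it is equal to $e_-$ or to $e_+$. Applying the functor $(\,\cdot\,)_{\geq w}$ in the first case, and $(\,\cdot\,)_{\leq w}$ in the second, gives the result.
\end{proof}

\begin{definition}
Let $I$ be a gap of level $j\geq1$. An object $F\in\D(\R^n)$ is \emph{concentrated on $I$} if $F_{\{q\notin I\}}$ is $b_j$-torsion.
\end{definition}

A lens lying over $I$ is concentrated on $I$.

\begin{lemma}\label{lem:location}
Let $A$ be an $h_j$-atom with $\ms(A)\subset U_W$, and let $J$ be a gap of level $j$.
\begin{enumerate}
\item If $A$ is $2b_j$-linked with an object $F$ concentrated on $J$, then $A$ is concentrated on $J$.
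\item If $A$ is concentrated on $J$ and also on a gap $I$ of level $i$, where $1\leq i\leq j$, then $J\subset I$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $b=b_j$.

(1) We first claim that objects $X$ and $Y$ are not $2b$-linked if $X_{\geq w}$ and $Y_{\leq w}$ are $b$-torsion for some $w$. These hypotheses are stable under shifts and translations, so it suffices to consider morphisms between $X$ and $Y$ themselves. Let $u\colon X\to Y$. The morphism $\tau_b(X)$ factors through $T_bX_{<w}\to T_bX$, and the composite $X_{<w}\to X\to Y$ factors through $Y_{<w}$. Hence $\tau_b\circ u=u\circ\tau_b$ factors through $T_bY_{<w}$, which is $b$-torsion. So $\tau_{2b}\circ u=0$. For a morphism $Y\to X$, use $Y_{>w}$ and $X_{>w}$ in the same way. This proves the claim.

Suppose that $J$ has a finite right endpoint $w$. Then $w\in W_j$ and $F_{\geq w}$ is $b$-torsion. By the claim, $A_{\leq w}$ is not $b$-torsion. By Lemma \ref{lem:wall}, $A_{\geq w}$ is $b$-torsion. Likewise, $A_{\leq w'}$ is $b$-torsion if $J$ has a finite left endpoint $w'$. The object $A_{\{q\notin J\}}$ is the direct sum of these at most two objects.

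(2) Otherwise $I\cap J=\varnothing$. Then $A_{\{q\in J\}}$ is $b_i$-torsion, and hence $b$-torsion. Since $A_{\{q\notin J\}}$ is $b$-torsion, $A$ is $2b$-torsion. This is impossible, because $2b<h_j$.
\end{proof}

\subsection{Detecting objects by lenses}

The next result is a quantitative relative of the propagation of torsion studied in \cite{GS}. It will be essential that the lenses are chosen before the object $F$, and that the constant $n+3$ does not depend on $K$.

\begin{proposition}\label{prop:detect}
Let $W$ be a wall system, let $K\subset\R^{2n}$ be compact, and let $h>0$. There is a finite set $\mathcal E$ of lenses of height $h$ in $U_W$ with the following property. If $F$ is tame, $\ms(F)\subset K$, and $F$ is not $(n+3)h$-torsion, then $F$ is $h/2$-linked with a member of $\mathcal E$.
\end{proposition}

\begin{proof}
Choose $L$ such that $|\xi|\leq L$ on $K$, and $\delta>0$ such that $L\delta<h/8$. Cover the projection of $K$ to $\R^n$ by finitely many open balls of radius $\delta/2$. For each ball, choose a lens $E_g$ of height $h$ in $U_W$ with $g$ supported in that ball. Let $\mathcal E$ be the set of these lenses.

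Let $F$ be as in the statement. By Lemma \ref{lem:ghost}, $\tau_h(F)$ is nonzero on the stalk of some $H^i(F)$ at some point $(x_0,t_0)$. The point $x_0$ lies in the projection of $K$, since $F$ vanishes over its complement. Let $V$ be the open ball of radius $\delta$ around $x_0$, and choose $E=E_g\in\mathcal E$ with $g$ supported in $V$. Let $G\in\D(\mathrm{pt})$ be the restriction of $F$ to $\{x_0\}\times\R$.

\emph{Step 1: a morphism into $G$.} There is a class $\gamma\in H^i((-\infty,t_0];G)$ whose restriction to $(-\infty,t_0-h]$ is nonzero. For $t\leq t_0$, regard the restriction of $\gamma$ to $(-\infty,t)$ as a morphism $\gamma_t\colon\kk_{(-\infty,t)}\to G[i]$. It is zero for very negative $t$, and nonzero for $t>t_0-h$. Put
\[
t_*=\inf\{t\leq t_0\colon\gamma_t\neq0\},\qquad a=t_*-h/8.
\]
Then $a+h\leq t_0$ and $\gamma_a=0$. Hence $\gamma_{a+h}$ factors through a morphism $u_0\colon\kk_{[a,a+h)}\to G[i]$. By naturality, $\tau_{3h/4}\circ u_0$ is a translate of the composite
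\[
\kk_{[a-3h/4,\,a+h/4)}\longrightarrow\kk_{[a,\,a+h)}\xrightarrow{\ u_0\ }G[i].
\]
Precomposing this with $\kk_{(-\infty,\,a+h/4)}\to\kk_{[a-3h/4,\,a+h/4)}$ gives $\gamma_{a+h/4}$, which is nonzero because $a+h/4>t_*$. After a translation, we have thus found
\[
u_1\colon\kk_{[0,h)}\to T_{-a}G[i]\quad\text{with}\quad\tau_{3h/4}\circ u_1\neq0.
\]

\emph{Step 2: a morphism into the constant family.} Let $\pi\colon V\times\R\to\R$ be the projection, and let $O=\{(x,t)\colon g(x)>0,\ t<g(x)\}$. The fiber of this open set over $t$ is an open ellipsoid if $t<h$, and is empty otherwise. Hence the natural map $R\pi_!\kk_O\to R\pi_!\kk_{V\times\R}\cong\kk_\R[-n]$ identifies $R\pi_!\kk_O$ with $\kk_{(-\infty,h)}[-n]$. Restricting to $\{t\geq0\}$ gives $R\pi_!E\cong\kk_{[0,h)}[-n]$. Since $\pi^!\cong\pi^{-1}[n]$, adjunction yields an isomorphism
\[
\Hom(\kk_{[0,h)},X)\cong\Hom(E,\pi^{-1}X),
\]
natural in $X$. Thus $u_1$ corresponds to a morphism $u_2\colon E\to T_{-a}\pi^{-1}G[i]$ with $\tau_{3h/4}\circ u_2\neq0$.

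\emph{Step 3: a morphism into $F$.} Let $H\in\D(V\times\R)$ be the inverse image of $F$ under $(x,s)\mapsto x_0+s(x-x_0)$. Then $H_0=\pi^{-1}G$, $H_1=F|_{V\times\R}$, and $|\zeta|\leq L\delta\tau$ on $\MS(H)$. Proposition \ref{prop:AI} gives $u\colon H_0\to T_{h/8}H_1$ and $v\colon H_1\to T_{h/8}H_0$ with $v\circ u=\tau_{h/4}$. Therefore
\[
v\circ\tau_{h/2}\circ u\circ u_2=\tau_{3h/4}\circ u_2\neq0,
\]
and so $\tau_{h/2}\circ(u\circ u_2)\neq0$. As $E$ is supported in $V\times\R$, morphisms from $E$ to a shifted translate of $F$ are the same as morphisms between the restrictions to $V\times\R$. We conclude that $E$ and $F$ are $h/2$-linked.
\end{proof}

\subsection{Invariance of the tree}

\begin{theorem}\label{thm:rigid}
Let $W$ and $W'$ be wall systems. If $U_W$ and $U_{W'}$ are symplectomorphic, then the trees $P(W)$ and $P(W')$ are isomorphic.
\end{theorem}

\begin{proof}
Write $U=U_W$ and $U'=U_{W'}$, and let $\varphi\colon U\to U'$ be a symplectomorphism. By Lemma \ref{lem:extend}, there are compactly supported Hamiltonian diffeomorphisms $\Psi_\nu$, for $\nu\in\N$, which agree with $\varphi$ on any given compact subset of $U$ once $\nu$ is large. Then $\Psi_\nu^{-1}$ agrees with $\varphi^{-1}$ on any given compact subset of $U'$ once $\nu$ is large. Choose $\widehat\Psi_\nu$ as in Theorem \ref{thm:GKS}, and let $\widehat\Psi_\nu^{-1}$ be a quasi-inverse.

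For every gap $I$ of $W$ of level $j\geq1$, fix a lens $E_I$ in $U$ of height $(n+4)h_j$ lying over $I$. For large $\nu$, the object $\widehat\Psi_\nu E_I$ satisfies
\[
\ms(\widehat\Psi_\nu E_I)\subset\varphi(\bx(E_I)),
\]
and it is not $(n+3)h_j$-torsion. By Proposition \ref{prop:detect}, it is $2b_j$-linked with a lens of height $h_j$ in $U'$, taken from a finite set that does not depend on $\nu$. In the same way, fix lenses $E'_{I'}$ for the gaps $I'$ of $W'$, and apply the proposition to $\widehat\Psi_\nu^{-1}E'_{I'}$.

There are only countably many gaps. Passing to a diagonal subsequence, we may therefore assume that for all gaps $I$ of $W$ and $I'$ of $W'$, of any level $j\geq1$, there are lenses $A'_I$ in $U'$ and $A_{I'}$ in $U$, both of height $h_j$, such that
\begin{itemize}
\item $\widehat\Psi_\nu E_I$ and $A'_I$ are $2b_j$-linked for all large $\nu$;
\item $\widehat\Psi_\nu^{-1}E'_{I'}$ and $A_{I'}$ are $2b_j$-linked for all large $\nu$.
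\end{itemize}
Let $f_j(I)$ be the gap of level $j$ over which $A'_I$ lies, and let $f'_j(I')$ be the gap of level $j$ over which $A_{I'}$ lies.

\emph{Claim.} Let $E'$ be a lens in $U'$ of height at least $h_j$ lying over $f_j(I)$. Then $\widehat\Psi_\nu^{-1}E'$ is concentrated on $I$ for all large $\nu$.

Lemma \ref{lem:chain} provides lenses $A'_I=L_0,L_1,\ldots,L_m=E'$ in $U'$, of height at least $h_j$, with consecutive terms $2b_j$-linked. For large $\nu$, each $\widehat\Psi_\nu^{-1}L_k$ is an $h_j$-atom with $\ms(\widehat\Psi_\nu^{-1}L_k)\subset U$. Moreover, consecutive terms of
\[
E_I,\quad\widehat\Psi_\nu^{-1}L_0,\quad\widehat\Psi_\nu^{-1}L_1,\quad\ldots,\quad\widehat\Psi_\nu^{-1}L_m
\]
are $2b_j$-linked. The first term is concentrated on $I$. By Lemma \ref{lem:location}(1), so are all the others, and the claim follows.

Now put $I'=f_j(I)$ and take $\nu$ large. By the claim, $\widehat\Psi_\nu^{-1}E'_{I'}$ is concentrated on $I$. It is also $2b_j$-linked with $A_{I'}$, so it is concentrated on $f'_j(I')$ by Lemma \ref{lem:location}(1). Lemma \ref{lem:location}(2) gives $f'_j(I')=I$. The situation is symmetric in $U$ and $U'$, so $f_j$ and $f'_j$ are mutually inverse bijections.

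Finally, let $I\in P_j(W)$ and $J\in P_{j+1}(W)$ satisfy $f_{j+1}(J)\subset f_j(I)$. The lens $E'=E'_{f_{j+1}(J)}$ lies over both of these gaps. By the claim, applied at levels $j$ and $j+1$, the $h_{j+1}$-atom $\widehat\Psi_\nu^{-1}E'$ is concentrated on both $I$ and $J$ for large $\nu$. Hence $J\subset I$ by Lemma \ref{lem:location}(2). Thus the bijections $f_j$ respect the parent of each gap. Together with the map between the roots, they form an isomorphism of trees.
\end{proof}

\section{Symplectomorphism of structures on \texorpdfstring{$\R^{2n}$}{R2n}}\label{sec:main}

\subsection{Constructing wall systems from graphs}

Let $\mathcal G$ be the Polish space of graphs with vertex set $\N$.

\begin{proposition}\label{prop:graphs}
One can assign a wall system $W^G$ to every $G\in\mathcal G$ so that:
\begin{enumerate}
\item if $G\cong G'$, then $P(W^G)$ and $P(W^{G'})$ are order isomorphic;
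\item if $P(W^G)$ and $P(W^{G'})$ are isomorphic, then $G\cong G'$;
\item the family $(U_{W^G})_{G\in\mathcal G}$ is Borel;
\item for every $G$, some nonempty open interval is disjoint from all the sets $W^G_j$.
\end{enumerate}
\end{proposition}

\begin{proof}
Fix a map $c\colon\Q\to\N$ all of whose fibers are dense. We divide the positive integers, which we call \emph{steps}, into consecutive blocks. The $m$-th block starts with a \emph{choice step}, at which a vertex $a_m$ is selected. It continues with two \emph{test steps} for each $i<m$, asking whether $a_i=a_m$ and whether $a_i$ is adjacent to $a_m$.

Let $T_G$ be the tree of finite sequences $(u_1,\ldots,u_j)$ of rationals subject to the following rules. At a choice step $k$, the number $u_k$ is arbitrary, and it selects the vertex $c(u_k)$. At a test step $k$, we require $u_k=0$ if the answer in $G$ is negative, and $u_k\in\{0,1\}$ if it is positive. Order each level lexicographically.

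Suppose that $f\colon G\to G'$ is an isomorphism. The usual back-and-forth argument gives an increasing bijection $\bar f$ of $\Q$ with $c\circ\bar f=f\circ c$. Applying $\bar f$ at the choice steps defines an isomorphism $T_G\to T_{G'}$ which is increasing on every level.

Conversely, suppose that $T_G$ and $T_{G'}$ are isomorphic as rooted trees. We build a branch of $T_G$ together with its image in $T_{G'}$. At each choice step we can prescribe the selected vertex on whichever side we like. Alternating between the two sides, we arrange that the selected vertices $(a_m)$ and $(a'_m)$ exhaust $G$ and $G'$. Corresponding nodes have the same number of children, so every test has the same answer on both sides. Hence $a_m\mapsto a'_m$ is a well-defined isomorphism from $G$ to $G'$.

For (1) and (2), it remains to realize $T_G$, with its order, as the tree of a wall system. Identify $\R$ with $(0,1)$ by a fixed increasing homeomorphism, and enumerate $\Q$ as $v_0=0,v_1,v_2,\ldots$. Assign the interval $(0,1)$ to the root. Suppose that a node of level $j-1$ has been assigned an interval $(a,a+\ell)$. Give its child with last entry $v_i$ the weight $1$ if $i=0$, and the weight $2^{-i-j}$ otherwise. Rescale the weights of the children so that their sum is $1$. A child of weight $\mu$, whose smaller siblings have total weight $\lambda$, is assigned the interval
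\[
(a+\lambda\ell,\ a+(\lambda+\mu)\ell).
\]
These intervals are disjoint, occur in the order of the children, and fill $(a,a+\ell)$ up to a null set. Let $W^G_j$ be the complement of the union of the intervals of level $j$. These sets are closed, nowhere dense and increasing, and $P(W^G)$ is order isomorphic to $T_G$.

Whether a given sequence belongs to $T_G$, and if so which interval it receives, depends on only finitely many pairs of vertices of $G$. A compact set $C$ lies in $U_{W^G}$ if and only if, for each $j$, the compact set of $q$-coordinates of the points of $C$ with $z\notin D_j$ is covered by finitely many intervals of level $j$. This proves (3). Finally, the nested intervals assigned to the sequences $(0,\ldots,0)$ have length at least $\prod_{j\geq1}(1+2^{-j})^{-1}>0$. This proves (4).
\end{proof}

\subsection{Borel reduction}

\begin{theorem}\label{thm:reduction}
Let $n\geq2$. There is a Borel map $G\mapsto\omega_G$ from $\mathcal G$ to $\mathcal S_n$ such that $\omega_G$ and $\omega_{G'}$ are symplectomorphic if and only if $G\cong G'$. Moreover, for every $G$, each of $(\R^{2n},\omega_G)$ and $(\R^{2n},\omega_0)$ embeds symplectically into the other.
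\end{theorem}

\begin{proof}
Apply Lemma \ref{lem:forms} to the family $(U_{W^G})$ of Proposition \ref{prop:graphs}. If $G\cong G'$, then $U_{W^G}$ and $U_{W^{G'}}$ are symplectomorphic by Proposition \ref{prop:graphs}(1) and Proposition \ref{prop:flexible}. The converse follows from Theorem \ref{thm:rigid} and Proposition \ref{prop:graphs}(2).

The domain $U_{W^G}$ is an open subset of $(\R^{2n},\omega_0)$. If $J$ is an interval as in Proposition \ref{prop:graphs}(4), then $U_{W^G}$ contains $T^*(J\times\R^{n-1})$, which is symplectomorphic to $(\R^{2n},\omega_0)$.
\end{proof}

Together with Proposition \ref{prop:upper}, this gives our main result.

\begin{corollary}\label{cor:main}
For every $n\geq2$, symplectomorphism of symplectic structures on $\R^{2n}$ is Borel bireducible with isomorphism of countable graphs. In particular, it is Borel complete, and its complexity is the same in all these dimensions.
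\end{corollary}

Isomorphism of countable graphs is a complete analytic set \cite{FS}, and this property passes upwards along Borel reductions between analytic equivalence relations.

\begin{corollary}
For every $n\geq2$, the set of pairs of symplectomorphic forms is a complete analytic subset of $\mathcal S_n\times\mathcal S_n$. Hence symplectomorphism is not Borel reducible to any Borel equivalence relation.
\end{corollary}

\section{Final comments and remarks}\label{sec:final}

The structures in Theorem \ref{thm:reduction} have a preferred scale, since the levels of the tree are read off from the areas of the windows. A symplectic manifold with a complete Liouville vector field is symplectomorphic to all its positive rescalings, so no such mechanism is available there. Encoding graphs into structures like those of \cite{SS,Mc,AS} would require a different invariant.

\begin{question}
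Let $n\geq3$. Is symplectomorphism Borel complete on the structures in $\mathcal S_n$ which come from complete Weinstein structures, not necessarily of finite type?
\end{question}

Our domains also contain arbitrarily large balls, and we used this to detect atoms by lenses. In a bounded domain the chambers would have to become small, and the loss of the factor $n+3$ in Proposition \ref{prop:detect} would have to be compared with their size.

\begin{question}
Is symplectomorphism Borel complete on the bounded open subsets of $(\R^4,\omega_0)$ that are diffeomorphic to $\R^4$?
\end{question}

\end{document}
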